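\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfp}{\mathbf p}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfo}{\mathbf o}
\newcommand{\bfP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\I}{\mathrm I}
\newcommand{\J}{\mathrm J}
\newcommand{\Lp}{\mathrm L}
\newcommand{\w}{\mathrm w}
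\newcommand{\dd}{\mathrm d}
\newcommand{\qedex}{\hfill$\triangle$}
\DeclareMathOperator*{\Min}{Min}
\DeclareMathOperator*{\Max}{Max}

\title[A Poisson construction of the Busemann process]{A Poisson construction of the Busemann process\\ in last-passage percolation and the inverse-gamma polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct exponential last-passage percolation together with its whole Busemann process, on all edges of a quadrant and in all directions at once, from independent planar Poisson processes of intensities $1,2,3,\dots$. Every weight and every Busemann increment is a second difference of the minimal cost of an interlacing array of Poisson points. Bates, Emrah, Martin, Sepp\"al\"ainen and Sorensen described the joint law in finitely many prescribed directions through an auxiliary environment that depends on those directions. Their identity in law becomes an almost sure identity inside our construction, which also solves their open problem of describing the jump processes of several edges jointly. The same proof covers inhomogeneous parameters and the inverse-gamma polymer. As an application, we show that every nontrivial extreme semi-infinite Gibbs measure of the i.i.d.\ inverse-gamma polymer is generated by the Busemann process.
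\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Busemann functions and infinite paths}
In a planar growth model, a Busemann function compares the passage times from two fixed vertices to a target that recedes in a given direction. Since the work of Newman \cite{New}, these limits have been a principal tool for studying infinite geodesics. Letting the direction vary produces the \emph{Busemann process}. In exponential last-passage percolation (LPP), its jumps mark the random directions in which semi-infinite geodesics are not unique, and it generates all nontrivial semi-infinite geodesics \cite{Cou,JRS23}.

For directed polymers, geodesics give way to Gibbs measures on semi-infinite paths \cite{GRSY,JR}. The solvable case is the inverse-gamma polymer of \cite{Sep12}. There the Busemann process jumps on a dense set of directions, and each jump produces two Gibbs measures with the same direction \cite{BFS}. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS26} recently proved, for general weights, that the extreme Gibbs measures form a closed and totally ordered set. They record as open, even in the solvable case, the question of whether the Busemann process generates all of them. For the corresponding results in the directed landscape, see \cite{Bus,RS}.

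\subsection{Joint distributions}
Fan and Sepp\"al\"ainen \cite{FS} found the joint law of finitely many Busemann functions of exponential LPP along a horizontal line, in terms of queues fed by infinite sequences. Bates, Fan and Sepp\"al\"ainen \cite{BFS} did the same for the inverse-gamma polymer. Bates, Emrah, Martin, Sepp\"al\"ainen and Sorensen \cite[Theorem 2.4]{BEMSS} then treated arbitrary edges in exponential LPP. They showed that the Busemann increments in a $k\times\ell$ box and in $d$ directions have the law of last-passage increments in an inhomogeneous environment of size $(k+d-1)\times(\ell+d-1)$. Independence and negative dependence properties across directions appear in \cite{Shen} and \cite{BS}.

In these descriptions the directions are chosen first, and the random input depends on the choice. The process in a continuum of directions has been described on a single edge, where it has independent increments \cite{FS,BFS}. Finding the joint law of these jump processes for several edges is posed as an open problem in \cite[Section 2.3]{BEMSS}.

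Our main result, Theorem \ref{T:main}, solves this problem. Its simplest instance reads as follows. Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes on $(0,1)\times(0,\infty)$, where $\Pi_m$ has constant intensity $m$. Index directions by $z\in(0,1)$ so that the horizontal Busemann increments $\sI^z_\bfu$ of exponential LPP have rate $z$. Then the Busemann process can be realized so that, for all $k$ and $z$ simultaneously, its left-continuous version satisfies
\begin{equation}\label{E:intro}
\sum_{i=1}^k\sI^{z-}_{(i,1)}=\min\bigl\{c_1+\dots+c_k:\ (t_m,c_m)\in\Pi_m,\ 0<t_k<\dots<t_1<z\bigr\}.
\end{equation}
The theorem gives formulas of this kind, in the same Poisson processes, for every edge of the quadrant and for the weights themselves. It goes beyond \cite[Theorem 2.4]{BEMSS} in three ways.
\begin{enumerate}[\normalfont(i)]
\item One random input serves all boxes and all directions, including the exceptional ones. The finite environments of \cite{BEMSS} are explicit functions of it (Corollary \ref{C:finite}).
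\item It holds for the inverse-gamma polymer as well as for LPP.
\item The underlying weights may have inhomogeneous row and column parameters.
\end{enumerate}
Because the formulas remain valid at the jumps, they allow us to answer the question from \cite{JRS26} for the inverse-gamma polymer (Theorem \ref{T:Gibbs}).

\subsection{Interlacing patterns and sorting}
We attach to each finite multiset $S$ of reals the minimal cost $H(S)$ of a Gelfand--Tsetlin pattern of Poisson points with boundary row $S$. Column parameters, row parameters and directions all enter as elements of $S$. When a list of reals is sorted by exchanging neighbors, each exchange is labeled by a second difference of $H$. The key fact, Theorem \ref{T:sort}, is that these labels are independent and have explicit laws.

Several ingredients come from earlier work.
\begin{itemize}
\item Labeling the letters of a reduced word by ratios of minors is the chamber ansatz of Berenstein, Fomin and Zelevinsky \cite{BFZ}. Expanding a determinant over interlacing arrays is classical for Chebyshev systems \cite{KS}.
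\item That braid moves preserve products of gamma laws is a result of Chhaibi \cite[Proposition 2.20]{Chh}; see \cite{BBO} for related results at zero temperature. In our setting this is the Burke property, which also drives the permutation invariance in \cite{BEMSS}. Braid relations for queueing maps are used in \cite{BS}.
\item We identify the Busemann limits by comparison with stationary models, following the method of \cite{GRSY,Sep18}.
\end{itemize}
Two further works are close in spirit. Jump rates proportional to the level arise from infinitesimal parameter swaps in the work of Petrov and Saenz on TASEP \cite{PS}. Dauvergne and Vir\'ag \cite{DV} build the directed landscape from its multi-path Busemann functions in one direction.

What is new here is the Poisson field $H$, its identification with the Busemann process, and the consequences. The proofs use no results from \cite{FS,BFS,BEMSS} and do not assume that Busemann limits exist.

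\subsection{Organization of the paper}
Section \ref{S:main} states Theorems \ref{T:main} and \ref{T:Gibbs} and derives two corollaries. The independence theorem is stated in Section \ref{S:sort} and proved in Section \ref{S:pfsort}. Section \ref{S:pfmain} proves Theorem \ref{T:main}, and Section \ref{S:pfGibbs} proves Theorem \ref{T:Gibbs}.

\subsection{Notation and conventions}
We write $[n]=\{1,\dots,n\}$, $\bfe_1=(1,0)$, $\bfe_2=(0,1)$, $\bfo=(1,1)$ and $|(i,j)|=i+j$. Vertices lie in $\Z_{>0}^2$ and are ordered coordinatewise. For a multiset $S$, the multiset $Sx$ has one more copy of $x$, and $x^k$ stands for $k$ copies of $x$.

The two temperatures are treated together through the following dictionary, where $(x_\kappa)$ is a countable family and $\lambda>0$.
\[
\begin{array}{c|c|c}
&\text{zero temperature (LPP)}&\text{positive temperature (polymer)}\\ \hline
\Max_\kappa x_\kappa&\sup_\kappa x_\kappa&\log\sum_\kappa e^{x_\kappa}\\
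\Min_\kappa x_\kappa&\inf_\kappa x_\kappa&-\log\sum_\kappa e^{-x_\kappa}\\
\nu_\lambda&\text{exponential law of rate }\lambda&\text{law of }-\log G,\ G\sim\mathrm{Gamma}(\lambda,1)\\
\varphi(\lambda)=\text{mean of }\nu_\lambda&1/\lambda&-\Gamma'(\lambda)/\Gamma(\lambda)
\end{array}
\]
Unless a temperature is specified, every statement holds in both cases. The operations $\Max$ and $\Min$ are monotone and associative, and addition distributes over them. If $X\sim\nu_\alpha$ and $Y\sim\nu_\beta$ are independent and $M=\Min\{X,Y\}$, then
\begin{equation}\label{E:Burke}
M\sim\nu_{\alpha+\beta},\quad\text{and $M$ is independent of $(X-M,Y-M)$.}
\end{equation}
This is memorylessness at zero temperature and beta--gamma independence at positive temperature.

\section{Main results for the Busemann process}\label{S:main}

\subsection{Passage times and increments}
Given real weights $\w$ and vertices $\bfu\le\bfv$, let
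\[
\Lp_{\bfu,\bfv}[\w]=\Max_\pi\sum_{\bfp\in\pi}\w_\bfp ,
\]
where $\pi$ runs over the up-right paths from $\bfu$ to $\bfv$, endpoints included. Put $\Lp_{\bfu,\bfv}=-\infty$ if $\bfu\not\le\bfv$. This is the last-passage time or the free energy, according to the temperature. For $\bfv\ge\bfu$ with $\bfv\ne\bfu$,
\begin{equation}\label{E:rec}
\Lp_{\bfu,\bfv}=\w_\bfu+\Max\{\Lp_{\bfu+\bfe_1,\bfv},\Lp_{\bfu+\bfe_2,\bfv}\},
\end{equation}
and we define the increments
\[
\I_{\bfu,\bfv}=\Lp_{\bfu,\bfv}-\Lp_{\bfu+\bfe_1,\bfv},\qquad \J_{\bfu,\bfv}=\Lp_{\bfu,\bfv}-\Lp_{\bfu+\bfe_2,\bfv}.
\]
The following monotonicity is standard.

\begin{lem}\label{L:comp}
Let $\bfv,\bfv'\ge\bfu$ differ from $\bfu$, with $\bfv'$ weakly to the right of and weakly below $\bfv$. Then $\I_{\bfu,\bfv}\ge\I_{\bfu,\bfv'}$ and $\J_{\bfu,\bfv}\le\J_{\bfu,\bfv'}$.
\end{lem}
\begin{proof}
Put $D(\bfv)=\Lp_{\bfu+\bfe_2,\bfv}-\Lp_{\bfu+\bfe_1,\bfv}\in[-\infty,\infty]$. By \eqref{E:rec}, $\I_{\bfu,\bfv}=\w_\bfu+\Max\{0,D(\bfv)\}$ and $\J_{\bfu,\bfv}=\w_\bfu+\Max\{0,-D(\bfv)\}$. Any path from $\bfu+\bfe_2$ to $\bfv'$ meets any path from $\bfu+\bfe_1$ to $\bfv$. Exchanging their tails at the first meeting is injective and preserves the total weight. Hence $D(\bfv')\le D(\bfv)$.
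\end{proof}

\subsection{Poisson construction of the Busemann process}
Let $\rho(c)=\one_{\{c>0\}}$ at zero temperature and $\rho(c)=\exp(-e^{-c})$ at positive temperature. Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes on $\R^2$, where
\[
\Pi_m\text{ has intensity }m\,\rho(c)\,\dd t\,\dd c .
\]
A point $(t,c)\in\Pi_m$ has \emph{level} $m$, \emph{location} $t$ and \emph{cost} $c$. For a bounded interval $A$ of length $|A|>0$,
\begin{equation}\label{E:minlaw}
\Min\{c:(t,c)\in\Pi_m,\ t\in A\}\sim\nu_{m|A|}.
\end{equation}
At positive temperature this holds because $y=e^{-c}$ maps $\rho(c)\,\dd c$ to the L\'evy measure $y^{-1}e^{-y}\,\dd y$ of the gamma process.

We work on the almost sure event on which the locations of each $\Pi_m$ are dense, no two points of any levels share a location, and $\sum_{(t,c)\in\Pi_m,\,t\in A}e^{-c}<\infty$ for all $m$ and all bounded $A$. Let $\Xi$ be the countable set of locations of $\Pi_1$.

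Consider a finite multiset $S=\{s_1\le\dots\le s_n\}$ of reals. Call a pair $(p,q)$ with $1\le p\le q\le n$ a \emph{frozen cell} if $s_p=s_q$, and a \emph{free cell} otherwise. Put $t_{p,q}=s_p$ on frozen cells. A \emph{pattern over $S$} is a choice of a point $(t_{p,q},c_{p,q})\in\Pi_{q-p}$ for each free cell such that
\begin{equation}\label{E:interlace}
t_{p,q-1}<t_{p,q}<t_{p+1,q}\qquad\text{for all free cells }(p,q).
\end{equation}
Define
\begin{equation}\label{E:H}
H(S)=\Min_{\text{patterns over }S}\ \sum_{(p,q)\text{ free}}c_{p,q},
\end{equation}
with $H(S)=0$ if there are no free cells. For $x<y$, define
\begin{equation}\label{E:W}
W(S;x,y)=H(Sxy)-H(Sx)-H(Sy)+H(S).
\end{equation}

The number $H(S)$ is finite. All locations in a pattern lie in $[s_1,s_n]$, so $H(S)>-\infty$. By density, a pattern can be built level by level provided the intervals in \eqref{E:interlace} are nonempty. This is clear at level one. For a free cell with $q\ge p+2$, the lower levels give $t_{p,q-1}\le t_{p+1,q-1}\le t_{p+1,q}$, and one inequality is strict because $(p,q-1)$ and $(p+1,q)$ cannot both be frozen.

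Now fix real parameters $(a_i)_{i\ge1}$ and $(b_j)_{j\ge1}$ such that
\begin{equation}\label{A:par}
\begin{gathered}
\inf_i a_i+\inf_j b_j>0,\text{ and for some $C<\infty$ the sets}\\
\{i:a_i\le C\}\text{ and }\{j:b_j\le C\}\text{ have positive lower density.}
\end{gathered}
\end{equation}
The \emph{i.i.d.\ case} is $a_i\equiv0$ and $b_j\equiv\theta>0$. Directions are indexed by the interval $\sZ=(-\inf_i a_i,\inf_j b_j)$ as follows. For $\bfv=(k,\ell)$, let $\zeta(\bfv)$ be the minimizer over the closure of $\sZ$ of the strictly convex function
\begin{equation}\label{E:M}
M_\bfv(z)=\sum_{i=1}^k\varphi(a_i+z)+\sum_{j=1}^\ell\varphi(b_j-z),\qquad\text{where }\varphi(0)=\infty.
\end{equation}
In the i.i.d.\ case, $\zeta(\bfv)$ depends only on $r=k/\ell$, through an increasing bijection from $(0,\infty)$ onto $(0,\theta)$. For LPP with $\theta=1$ it is the usual parameter $\sqrt r/(1+\sqrt r)$.

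For $\bfu=(i,j)$ and $z\in\sZ$, let $S_\bfu=\{-a_1,\dots,-a_{i-1},b_1,\dots,b_{j-1}\}$ and set
\begin{equation}\label{E:fields}
\omega_\bfu=W(S_\bfu;-a_i,b_j),\qquad \sI^z_\bfu=W(S_\bfu;-a_i,z),\qquad \sJ^z_\bfu=W(S_\bfu;z,b_j).
\end{equation}
The last two fields are the gradients of $B^z_\bfu=H(S_\bfu z)-H(S_\bfu)$:
\begin{equation}\label{E:B}
B^z_\bfo=0,\qquad \sI^z_\bfu=B^z_{\bfu+\bfe_1}-B^z_\bfu,\qquad \sJ^z_\bfu=B^z_{\bfu+\bfe_2}-B^z_\bfu .
\end{equation}

\begin{thm}[Poisson construction]\label{T:main}
Assume \eqref{A:par}. At either temperature, the following hold.
\begin{enumerate}[\normalfont(a)]
\item The weights $\omega_{(i,j)}$ are independent, and $\omega_{(i,j)}\sim\nu_{a_i+b_j}$.
\item Almost surely, each function $z\mapsto B^z_\bfu$ is continuous at every point of $\sZ\setminus\Xi$ and has finite one-sided limits $B^{z\pm}_\bfu$ at every point of $\sZ$. The same is therefore true of $\sI^z_\bfu$ and $\sJ^z_\bfu$.
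\item The fields $(\sI^{z\pm},\sJ^{z\pm})_{z\in\sZ}$ form the Busemann process of $\omega$. Precisely, the following holds almost surely. For all $\bfu$, all $z\in\sZ$, and all sequences $\bfv_n$ with both coordinates tending to infinity and $\zeta(\bfv_n)\to z$,
\begin{align*}
\sI^{z+}_\bfu&\le\liminf_{n\to\infty}\I_{\bfu,\bfv_n}[\omega]\le\limsup_{n\to\infty}\I_{\bfu,\bfv_n}[\omega]\le\sI^{z-}_\bfu,\\
\sJ^{z-}_\bfu&\le\liminf_{n\to\infty}\J_{\bfu,\bfv_n}[\omega]\le\limsup_{n\to\infty}\J_{\bfu,\bfv_n}[\omega]\le\sJ^{z+}_\bfu .
\end{align*}
In particular, if $z\notin\Xi$, the increments converge to $\sI^z_\bfu$ and $\sJ^z_\bfu$.
\end{enumerate}
\end{thm}

\begin{rem}[Scope]
A fixed $z$ almost surely avoids $\Xi$, so \eqref{E:fields} gives the joint law of the weights and all their Busemann functions with parameter in $\sZ$. In the i.i.d.\ case this covers every direction in the open quadrant, and translation invariance determines the law on all of $\Z^2$. The existence of the limits was known in the i.i.d.\ case (see \cite{GRSY,Sep18}) and for a large class of inhomogeneous exponential models \cite{EJS}. The content of the theorem is the formula. We do not treat the further Busemann functions of inhomogeneous models, studied in \cite{EJS}, for which $\zeta(\bfv_n)$ tends to an endpoint of $\sZ$.\qedex
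\end{rem}

\begin{rem}[Exact sampling]
The values $B^z_\bfu$ for $\bfu\in[k]\times[\ell]$ involve only $\Pi_1,\dots,\Pi_{k+\ell-2}$, restricted to a bounded interval of locations. By part (b), the minima that define them are bounded when $z$ ranges over a compact interval in $\sZ$. At zero temperature costs are positive, so only the finitely many points with cost at most this bound matter. One may reveal points in order of increasing cost and stop when the next cost exceeds all the current minima. This samples the process exactly, on the whole box and the whole interval of directions, from almost surely finitely many random variables.\qedex
\end{rem}

\begin{exmpl}[The corner square]
In the i.i.d.\ case, $\omega_\bfo$, $\sI^z_\bfo$ and $\sJ^z_\bfo$ are the $\Min$ of the level-one costs over the locations in $(0,\theta)$, $(0,z)$ and $(z,\theta)$, respectively. Thus $\sI^z_\bfo$ is a record process at zero temperature, and $\exp(-\sI^z_\bfo)$ is a gamma process at positive temperature. These are equivalent forms of the single-edge results of \cite{FS,BFS}. At the opposite corner of the square,
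\[
B^z_{(2,2)}=\Min\{c_1+c_1'+c_2:\ 0<t_1<z<t_1'<\theta,\ t_1<t_2<t_1'\}-\omega_\bfo,
\]
where $(t_1,c_1),(t_1',c_1')\in\Pi_1$ and $(t_2,c_2)\in\Pi_2$.\qedex
\end{exmpl}

\subsection{Finitely many directions}
The two corollaries below concern the i.i.d.\ case. Their proofs use Theorem \ref{T:sort}.

Fix $k,\ell\ge1$ and $0<z_1<\dots<z_d<\theta$. Define
\[
(x_i)_{i\in[k+d-1]}=(0^{k-1},z_1,\dots,z_d),\qquad (y_j)_{j\in[\ell+d-1]}=(\theta^{\ell-1},z_d,\dots,z_1),
\]
and $S'_{(i,j)}=\{x_1,\dots,x_{i-1},y_1,\dots,y_{j-1}\}$. Let $\eta_{(i,j)}=W(S'_{(i,j)};x_i,y_j)$ if $x_i<y_j$, and $\eta_{(i,j)}=0$ otherwise. For $p\in[d]$, let $\bfv_p=(k+p-1,\ell+d-p)$.

\begin{cor}\label{C:finite}
The weights $\eta$ are independent, with $\eta_{(i,j)}\sim\nu_{y_j-x_i}$ when $x_i<y_j$. Almost surely, for all $p\in[d]$,
\[
\sI^{z_p}_\bfu=\I_{\bfu,\bfv_p}[\eta]\ \text{ for }\bfu\in[k-1]\times[\ell],\qquad
\sJ^{z_p}_\bfu=\J_{\bfu,\bfv_p}[\eta]\ \text{ for }\bfu\in[k]\times[\ell-1].
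\]
\end{cor}

At zero temperature with $\theta=1$, the resulting equality in law is \cite[Theorem 2.4]{BEMSS}. At positive temperature, environments of this type were introduced by Chaumont \cite{Cha} and by Barraquand and Le Doussal \cite{BLD} as stationary models for non-intersecting polymers. As noted in \cite{BEMSS}, a connection with Busemann functions was conjectured in \cite{BLD}.

\begin{proof}
Start from the list $(0^{k-1},z_1,\dots,z_d,\theta^{\ell-1})$. For $j=1,2,\dots$ in turn, move $y_j$ to the left past all smaller entries. When it passes $x_i$, the entries to the left of the pair form $S'_{(i,j)}$. Theorem \ref{T:sort}(b) gives the law of $\eta$.

Fix $p$ and put $G_\bfu=H(S'_\bfu z_p)-H(S'_\bfu)$ for $\bfu=(i,j)\le\bfv_p$. Along the edges of this rectangle,
\[
G_{\bfu+\bfe_1}-G_\bfu=W(S'_\bfu;x_i,z_p),\qquad G_{\bfu+\bfe_2}-G_\bfu=W(S'_\bfu;z_p,y_j).
\]
On the top row $y_j=z_p$, so the first increment is $\eta_\bfu$. On the rightmost column $x_i=z_p$, so the second is $\eta_\bfu$. Elsewhere $x_i<z_p<y_j$, and the $\Min$ of the two increments is $\eta_\bfu$ by Theorem \ref{T:sort}(a). Since $\eta_{\bfv_p}=0$, backward induction with \eqref{E:rec} gives $\Lp_{\bfu,\bfv_p}[\eta]=G_{\bfv_p}-G_\bfu$. For $\bfu\in[k]\times[\ell]$ we have $S'_\bfu=S_\bfu$ and hence $G_\bfu=B^{z_p}_\bfu$.
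\end{proof}

\subsection{Busemann process on a horizontal line}
For $0\le p<k$, let
\begin{equation}\label{E:T}
T_{p,k}(z)=\Min\{c_{p+1}+\dots+c_k:\ (t_m,c_m)\in\Pi_m,\ 0<t_k<\dots<t_{p+1}<z\},
\end{equation}
and let $T_{k,k}=0$. These functions are nonincreasing and left-continuous. The right limit $T_{p,k}(z+)$ is obtained by allowing $t_{p+1}=z$.

\begin{cor}\label{C:line}
In the i.i.d.\ case the following hold.
\begin{enumerate}[\normalfont(a)]
\item $\sI^z_{(1,1)}+\dots+\sI^z_{(k,1)}=T_{0,k}(z)$ for all $k\ge1$ and $z\in(0,\theta)$.
\item For each $n$, the array $(T_{p,k}(z+))_{0\le p<k\le n}$ is a time-homogeneous Markov process in $z$. At a point $(z,c)\in\Pi_m$, the only entries that can jump are
\begin{equation}\label{E:jump}
T_{m-1,k}(z+)=\Min\{T_{m-1,k}(z),\ c+T_{m,k}(z)\},\qquad m\le k\le n.
\end{equation}
At zero temperature the array is piecewise constant, with finitely many jumps in each compact subset of $(0,\theta)$.
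\item Almost surely, the set of $z\in(0,\theta)$ such that $B^{z-}_\bfu\ne B^{z+}_\bfu$ for some $\bfu$ equals $\Xi\cap(0,\theta)$.
\end{enumerate}
\end{cor}

\begin{proof}
The patterns over $0^kz$ are the chains in \eqref{E:T} with $p=0$, and $H(0^k)=0$. So $B^z_{(k+1,1)}=T_{0,k}(z)$, which proves (a) and \eqref{E:intro}.

For $z<z'$, define $T_{p,q}(z,z']$ as in \eqref{E:T} but with locations in $(z,z']$. Splitting a chain at $z$ gives
\[
T_{p,k}(z'+)=\Min_{p\le q\le k}\{T_{p,q}(z,z']+T_{q,k}(z+)\}.
\]
The array $T(z,z']$ is independent of the points located in $(0,z]$, and its law depends only on $z'-z$. This is the Markov property. Formula \eqref{E:jump} holds because no two points share a location. At zero temperature, the points that affect the array after time $z$ have cost at most $\max_{p<k\le n}T_{p,k}(z)$, and there are finitely many such points with level at most $n$ and location in $(0,\theta)$.

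For (c), one inclusion is Theorem \ref{T:main}(b). At positive temperature the other follows from \eqref{E:jump} with $m=k=1$. At zero temperature, \eqref{E:jump} reduces it to showing that
\begin{equation}\label{E:unbdd}
\sup_k\,\{T_{0,k}(z)-T_{1,k}(z)\}=\infty
\end{equation}
for every $z\in\Xi\cap(0,\theta)$. The left side does not involve points located at $z$. By the Mecke formula, it suffices to prove \eqref{E:unbdd} almost surely for each fixed $z$.

Let $X_i=W(0^{i-1};0,z)$ and $Y_i=W(0^{i-1}z;0,z)$. These are i.i.d.\ with law $\nu_z$, by Theorem \ref{T:sort}(b) applied to the lists $(0^k,z,z)$. Telescoping gives $\sum_{i\le k}X_i=T_{0,k}(z)$ and $\sum_{i\le k}Y_i=H(0^kzz)-T_{0,k}(z)$. A pattern over $0^kzz$ consists of a chain on levels $1,\dots,k$ and a chain on levels $2,\dots,k+1$, both located in $(0,z)$. Thus $H(0^kzz)\ge T_{0,k}(z)+T_{1,k+1}(z)$, and
\[
T_{0,k+1}(z)-T_{1,k+1}(z)\ge\sum_{i=1}^k(X_i-Y_i).
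\]
The right side is a nondegenerate symmetric random walk, so it is unbounded above.
\end{proof}

\subsection{Semi-infinite Gibbs measures}
Consider the i.i.d.\ case at positive temperature, so that the weights $e^{\omega_\bfu}$ are inverse-gamma with shape $\theta$. A probability measure on infinite up-right paths from $\bfo$ is a \emph{Gibbs measure} if, given that the path visits $\bfv$, its initial segment $\pi$ from $\bfo$ to $\bfv$ has probability proportional to $\exp\sum_{\bfp\in\pi}\omega_\bfp$. Equivalently, there is a function $h\ge0$ such that each such segment has unconditional probability $h(\bfv)\exp\sum_{\bfp\in\pi\setminus\{\bfv\}}\omega_\bfp$. These probabilities are consistent exactly when
\begin{equation}\label{E:harm}
h(\bfo)=1\quad\text{and}\quad e^{-\omega_\bfu}h(\bfu)=h(\bfu+\bfe_1)+h(\bfu+\bfe_2)\quad\text{for all }\bfu .
\end{equation}
So the Gibbs measures are in affine bijection with the convex set $\sH$ of nonnegative solutions of \eqref{E:harm}.

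For $z\in(0,\theta)$, let $h^{z\pm}(\bfu)=\exp(-B^{z\pm}_\bfu)$. Let $h^{0-}=h^{0+}$ and $h^{\theta-}=h^{\theta+}$ be the two trivial elements of $\sH$, corresponding to the vertical and the horizontal straight path, respectively. Finally, let $K_\bfv(\bfu)=\exp(\Lp_{\bfu,\bfv}[\omega]-\Lp_{\bfo,\bfv}[\omega])$.

\begin{thm}[Classification of Gibbs measures]\label{T:Gibbs}
In the i.i.d.\ inverse-gamma polymer, the following hold almost surely.
\begin{enumerate}[\normalfont(a)]
\item Whenever $|\bfv_n|\to\infty$ and $\zeta(\bfv_n)\to z\in[0,\theta]$, every pointwise limit point of $K_{\bfv_n}$ is a convex combination of $h^{z-}$ and $h^{z+}$.
\item The extreme points of $\sH$ are exactly the functions $h^{z-}$ and $h^{z+}$ for $z\in[0,\theta]$.
\end{enumerate}
\end{thm}

By Corollary \ref{C:line}(c), a parameter $z\in(0,\theta)$ contributes two extreme measures if $z\in\Xi$, and one otherwise. By translation invariance, the classification holds simultaneously for all roots in $\Z^2$.

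\subsection{Proof sketch}
The factor $m$ in the intensity of $\Pi_m$ can be understood on a lattice. Round the locations to grids of mesh $\delta$, shifted by $\delta/2$ from one level to the next. Over a block of consecutive grid points there is then only one interlacing array. Hence the second difference of $H$ at the two ends $x$ and $y=x+m\delta$ of the block is the $\Min$ of the level-$m$ costs in one grid cell. By \eqref{E:minlaw} its law is $\nu_{m\delta}=\nu_{y-x}$, and different pairs use different cells. This proves independence of the labels for one way of sorting the grid. Braid moves carry it to all other ways, and we let $\delta\to0$.

It follows that $B^z$ is a stationary model over the environment $\omega$ for each $z$, and a comparison argument identifies it with the Busemann function.

For Theorem \ref{T:Gibbs}, total positivity places the points $(K_\bfv(2,1),K_\bfv(k+1,1))$ on a convex curve as $\bfv$ moves along an antidiagonal. A jump of the Busemann process leaves a gap in the limit curve. By \eqref{E:jump}, the chord across the gap has the same slope as the curve just before it. Convexity then forces every limit point in the gap onto the chord.

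\section{Independence along sorting sequences}\label{S:sort}

An \emph{ascent swap} in a finite list of reals exchanges two neighboring entries $x<y$, where $x$ is on the left before the swap. Its \emph{gap} is $y-x$. Its \emph{label} is $W(S;x,y)$, where $S$ is the multiset of entries to the left of the pair. Equal entries are never exchanged.

\begin{thm}\label{T:sort}
\leavevmode
\begin{enumerate}[\normalfont(a)]
\item For each finite multiset $S$ and reals $x<y<z$, almost surely
\[
W(S;x,z)=\Min\{W(S;x,y),W(S;y,z)\}.
\]
\item Fix a finite list of reals and a sequence of ascent swaps performed on it in succession. The labels of these swaps are independent, and a swap with gap $\lambda$ has a label with law $\nu_\lambda$.
\end{enumerate}
\end{thm}

The initial list may be in any order and may have repeated entries. In part (a), the points $x,y,z$ may belong to $S$.

\section{Proof of independence}\label{S:pfsort}

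\subsection{The lattice model}
Fix $\delta>0$ and let $\Lambda_m=\delta(\Z+m/2)$ for $m\ge0$. For $m\ge1$ and $y\in\Lambda_m$, put
\[
\xi_m(y)=\Min\{c:(t,c)\in\Pi_m,\ y-\delta/2\le t<y+\delta/2\}.
\]
These variables are independent, and $\xi_m(y)\sim\nu_{m\delta}$ by \eqref{E:minlaw}. For a set $S=\{s_1<\dots<s_n\}\subset\Lambda_0$, a \emph{lattice pattern} over $S$ is an array of points $y_{p,q}\in\Lambda_{q-p}$, $1\le p\le q\le n$, such that $y_{p,p}=s_p$ and $y_{p,q-1}<y_{p,q}<y_{p+1,q}$ for $p<q$. Exactly one point of $\Lambda_{m+1}$ lies between two consecutive points of $\Lambda_m$, so the set of lattice patterns is finite and nonempty. Let
\[
H^\delta(S)=\Min_{\text{lattice patterns}}\ \sum_{p<q}\xi_{q-p}(y_{p,q}),
\]
and define $W^\delta$ from $H^\delta$ as in \eqref{E:W}.

\begin{lem}\label{L:three}
Let $S\subset\Lambda_0$ be finite, and let $x<y<z$ lie in $\Lambda_0\setminus S$. Then
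\[
W^\delta(S;x,z)=\Min\{W^\delta(S;x,y),W^\delta(S;y,z)\}.
\]
\end{lem}
\begin{proof}
Fix $\beta>0$ and put $\gamma_m(y)=e^{-\beta\xi_m(y)}$. Let $\Delta(S)$ be the sum of $\prod_{p<q}\gamma_{q-p}(y_{p,q})$ over the lattice patterns over $S$, with $\Delta(\varnothing)=1$.

We first write $\Delta$ as a determinant. By induction on $k$, choose functions $F_{m,k}:\Lambda_m\to\R$ with $F_{m,0}=1$ and
\[
F_{m,k}(y+\delta/2)-F_{m,k}(y-\delta/2)=\gamma_{m+1}(y)F_{m+1,k-1}(y),\qquad y\in\Lambda_{m+1},\ k\ge1 .
\]
Let $s_1<\dots<s_n$ lie in $\Lambda_m$. Subtracting consecutive rows and using multilinearity,
\begin{align*}
\det[F_{m,k-1}(s_p)]_{p,k\in[n]}&=\det[F_{m,k}(s_{p+1})-F_{m,k}(s_p)]_{p,k\in[n-1]}\\
&=\sum_{\substack{y_1,\dots,y_{n-1}\in\Lambda_{m+1}\\ s_p<y_p<s_{p+1}}}\ \prod_{p=1}^{n-1}\gamma_{m+1}(y_p)\cdot\det[F_{m+1,k-1}(y_p)]_{p,k\in[n-1]}.
\end{align*}
Iterating from $m=0$ gives $\Delta(S)=\det[F_{0,k-1}(s_p)]_{p,k\in[n]}$.

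Now let $|S|=n$. Let $\Phi(x)$ be the determinant with rows indexed by $s_1,\dots,s_n,x$, in this order, and columns $F_{0,0},\dots,F_{0,n}$. Let $\Psi(x)$ be the same determinant with the last column replaced by $F_{0,n+1}$. Put $\epsilon(x)=(-1)^{\#\{s\in S:\,s>x\}}$, so that $\Phi(x)=\epsilon(x)\Delta(Sx)$. For $x<y$, the determinant with rows $s_1,\dots,s_n,x,y$ and columns $F_{0,0},\dots,F_{0,n+1}$ equals $\epsilon(x)\epsilon(y)\Delta(Sxy)$. The Desnanot--Jacobi identity for its last two rows and columns reads
\[
\epsilon(x)\epsilon(y)\Delta(Sxy)\Delta(S)=\Phi(x)\Psi(y)-\Phi(y)\Psi(x).
\]
Dividing by $\Phi(x)\Phi(y)$, we get
\[
R(x,y):=\frac{\Delta(Sxy)\Delta(S)}{\Delta(Sx)\Delta(Sy)}=\frac{\Psi(y)}{\Phi(y)}-\frac{\Psi(x)}{\Phi(x)}.
\]
Hence $R(x,z)=R(x,y)+R(y,z)$. With $\beta=1$, this is the claim at positive temperature. At zero temperature, apply $-\beta^{-1}\log$ to both sides and let $\beta\to\infty$, noting that $-\beta^{-1}\log\Delta\to H^\delta$.
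\end{proof}

\subsection{Braid moves}
\begin{lem}\label{L:lattice}
Theorem \ref{T:sort}(b) holds for lists of distinct points of $\Lambda_0$, with $W^\delta$ in place of $W$.
\end{lem}
\begin{proof}
Let $w_1<\dots<w_N$ be consecutive points of $\Lambda_0$ that include all entries of the list. Append the unused points to the right end of the list; this changes no label. Any arrangement can be reached from the increasing one by ascent swaps, and can be taken to the decreasing one by ascent swaps. So the given swaps form part of a \emph{complete} sequence, meaning one that leads from $(w_1,\dots,w_N)$ to $(w_N,\dots,w_1)$. It suffices to treat complete sequences.

Consider first the complete sequence that moves $w_1$ to the right end, then moves $w_2$ right until it is next to $w_1$, and so on. The swap of $w_p$ and $w_q$, for $p<q$, has label $W^\delta(\{w_{p+1},\dots,w_{q-1}\};w_p,w_q)$. Over a set of consecutive points there is only one lattice pattern, so
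\[
H^\delta(\{w_p,\dots,w_q\})=\sum_{p\le p'<q'\le q}\xi_{q'-p'}\Bigl(\frac{w_{p'}+w_{q'}}2\Bigr).
\]
The label is therefore $\xi_{q-p}((w_p+w_q)/2)$. These variables are independent, with laws $\nu_{(q-p)\delta}=\nu_{w_q-w_p}$, as required.

Complete sequences are the reduced words of the longest permutation of $[N]$. By the Matsumoto--Tits theorem \cite[Theorem 3.3.1]{BB}, any two are connected by moves of two kinds. The first kind interchanges two successive swaps at disjoint pairs of positions, which changes no label. The second kind is a braid move. It applies when three successive swaps reverse three neighboring entries $x<y<z$, and it replaces one of the following routes by the other:
\[
xyz\to yxz\to yzx\to zyx,\qquad\qquad xyz\to xzy\to zxy\to zyx .
\]
All other labels are unchanged. Let $S$ be the set of entries to the left of the triple. The labels on the two routes are, respectively,
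\begin{align*}
X&=W^\delta(S;x,y),& Y&=W^\delta(S;y,z),& U&=W^\delta(Sy;x,z),\\
X'&=W^\delta(Sz;x,y),& Y'&=W^\delta(Sx;y,z),& U'&=W^\delta(S;x,z).
\end{align*}
Each of $X'-X$, $Y'-Y$ and $U-U'$ equals the third mixed difference of $H^\delta$ at $S$ in $x,y,z$. Together with Lemma \ref{L:three}, this gives
\[
U'=\Min\{X,Y\},\qquad X'=(X-U')+U,\qquad Y'=(Y-U')+U .
\]
Thus the map $(X,Y,U)\mapsto(X',Y',U')$ exchanges $M=\Min\{X,Y\}$ with $U$ and keeps the pair $(X-M,Y-M)$ fixed. It is an involution, and by \eqref{E:Burke} it preserves $\nu_{y-x}\otimes\nu_{z-y}\otimes\nu_{z-x}$. So the claimed joint law of the labels survives a braid move in either direction.
\end{proof}

\subsection{The continuum limit}
We use the following elementary fact.

\begin{lem}\label{L:cont}
Let $(c_\kappa)$ be a countable family of reals with $\sum_\kappa e^{-c_\kappa}<\infty$. Let $A_n$ and $A\ne\varnothing$ be sets of indices with $\one_{A_n}\to\one_A$ pointwise. Then $\Min_{\kappa\in A_n}c_\kappa\to\Min_{\kappa\in A}c_\kappa\in\R$.
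\end{lem}
\begin{proof}
At positive temperature this is dominated convergence. At zero temperature, fix $\kappa_0\in A$. Only finitely many $\kappa$ have $c_\kappa\le c_{\kappa_0}$, and for large $n$ the sets $A_n$ and $A$ agree on those indices.
\end{proof}

In our applications, $\kappa$ ranges over all ways to assign to each free cell $(p,q)$ a point of $\Pi_{q-p}$ located in a fixed bounded interval, and $c_\kappa$ is the total cost. Then $\sum_\kappa e^{-c_\kappa}$ is a finite product of finite sums.

For $s\in\R$ and $i\ge1$, let $s^\delta_i=\delta(\lfloor s/\delta\rfloor+i)$. If the multiset $S$ contains $n_s$ copies of $s$, let
\[
S^\delta=\{s^\delta_i:s\in S,\ i\in[n_s]\},\qquad C^\delta_s(n)=H^\delta(\{s^\delta_1,\dots,s^\delta_n\}).
\]
For small $\delta$, the blocks belonging to different values $s$ are disjoint and are ordered as those values are.

\begin{lem}\label{L:limit}
For each finite multiset $S$, almost surely $H^\delta(S^\delta)-\sum_sC^\delta_s(n_s)\to H(S)$ as $\delta\to0$. The sum is over the distinct values in $S$.
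\end{lem}
\begin{proof}
The cells that are frozen for $S$ are those whose two indices lie in one block of $S^\delta$. A block consists of consecutive lattice points. So in every lattice pattern over $S^\delta$, the entries on these cells are forced, they contribute $\sum_sC^\delta_s(n_s)$ in total, and the entry on the frozen cell $(p,q)$ tends to $s_p$ as $\delta\to0$.

Now insert the definition of $\xi_{q-p}$ on each free cell and use distributivity. This shows that $H^\delta(S^\delta)-\sum_sC^\delta_s(n_s)$ is the $\Min$ of the total cost over a set of assignments of points $(t_{p,q},c_{p,q})\in\Pi_{q-p}$ to the free cells. An assignment belongs to this set if \eqref{E:interlace} holds after each $t_{p,q}$ is rounded to $\Lambda_{q-p}$ and the frozen entries are given their forced values. For $\delta\le1$, all locations involved lie in a fixed bounded interval.

Each inequality in \eqref{E:interlace} compares a location either with a location of a different level or with an element of $S$. Almost surely, the two numbers compared are never equal. Hence, for each fixed assignment and all small $\delta$, the rounded inequalities hold if and only if the original ones do. Lemma \ref{L:cont} completes the proof.
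\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sort}]
Let $x<y$. The terms $C^\delta_s$ cancel in the second difference \eqref{E:W}, so Lemma \ref{L:limit} gives
\begin{equation}\label{E:Wlim}
W^\delta(S^\delta;x^\delta_{n_x+1},y^\delta_{n_y+1})\to W(S;x,y)\quad\text{almost surely.}
\end{equation}
Part (a) follows from \eqref{E:Wlim} and Lemma \ref{L:three}.

For part (b), replace the $i$th occurrence from the left of each value $s$ in the initial list by $s^\delta_i$. For small $\delta$, we obtain a list of distinct lattice points on which the given swaps are still ascent swaps. Equal entries of the original list keep their relative order throughout. Therefore a swap with label $W(S;x,y)$ has as its lattice label the left side of \eqref{E:Wlim}. By Lemma \ref{L:lattice}, the lattice labels are independent with laws given by the lattice gaps. These gaps converge to the original ones, and $\lambda\mapsto\nu_\lambda$ is weakly continuous. The claim follows from \eqref{E:Wlim}.
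\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:pfmain}

\subsection{The weights and the one-sided limits}
For part (a), start from the list $(-a_1,\dots,-a_k,b_1,\dots,b_\ell)$. Move $b_1$ to the left past all the $-a_i$, then do the same with $b_2$, and so on. These are ascent swaps by \eqref{A:par}. The swap of $-a_i$ and $b_j$ has label $\omega_{(i,j)}$ and gap $a_i+b_j$. Since $k$ and $\ell$ are arbitrary, Theorem \ref{T:sort}(b) proves (a).

For part (b), note that each $z\in\sZ$ lies strictly above all the $-a_i$ and strictly below all the $b_j$. So the position of $z$ in $S_\bfu z$ and the set of free cells do not depend on $z$. Moreover, $z$ enters \eqref{E:interlace} only through comparisons with level-one locations. For each assignment of points to the free cells, the indicator of being a pattern over $S_\bfu z'$ therefore converges as $z'\uparrow z$ and as $z'\downarrow z$. Both limiting sets contain the patterns over $S_\bfu z$, and they contain nothing else if $z\notin\Xi$. Lemma \ref{L:cont} proves (b).

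\subsection{Stationary models}
By Theorem \ref{T:sort}(a), almost surely, for all $\bfu$ and all rational $s<t$ in $\sZ$,
\begin{equation}\label{E:recover}
\omega_\bfu=\Min\{\sI^s_\bfu,\sJ^s_\bfu\},\quad\text{that is,}\quad -B^s_\bfu=\omega_\bfu+\Max\{-B^s_{\bfu+\bfe_1},-B^s_{\bfu+\bfe_2}\},
\end{equation}
and
\begin{equation}\label{E:mono}
\sI^t_\bfu=\Min\{\sI^s_\bfu,W(S_\bfu;s,t)\}\le\sI^s_\bfu,\qquad \sJ^s_\bfu=\Min\{W(S_\bfu;s,t),\sJ^t_\bfu\}\le\sJ^t_\bfu .
\end{equation}
Write $\bfv^+=\bfv+\bfe_1+\bfe_2$.

\begin{lem}\label{L:LLN}
Almost surely, the following holds for all rational $s<t$ in $\sZ$ and all sequences with $|\bfv_n|\to\infty$. If $\zeta(\bfv_n)\ge t$ for large $n$, then $B^s_{\bfv_n^+}-B^t_{\bfv_n^+}\to\infty$. If $\zeta(\bfv_n)\le s$ for large $n$, then $B^t_{\bfv_n^+}-B^s_{\bfv_n^+}\to\infty$.
\end{lem}
\begin{proof}
Fix $s\in\sZ$. For $\bfv=(k,\ell)$, \eqref{E:B} gives
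\[
B^s_{\bfv^+}=\sum_{i=1}^k\sI^s_{(i,1)}+\sum_{j=1}^\ell\sJ^s_{(k+1,j)} .
\]
In the list $(-a_1,\dots,-a_k,s,b_1,\dots,b_\ell)$, moving $s$ to the left end produces the terms of the first sum as labels. Moving it instead to the right end produces those of the second. By Theorem \ref{T:sort}(b), each sum has independent terms, with laws $\nu_{a_i+s}$ and $\nu_{b_j-s}$ respectively. In particular, $B^s_{\bfv^+}$ has mean $M_\bfv(s)$.

For $r\ge2$, the $r$th cumulant of $\nu_\lambda$ is $(r-1)!\,\lambda^{-r}$ at zero temperature and $(r-1)!\sum_{n\ge0}(\lambda+n)^{-r}$ at positive temperature. The parameters $a_i+s$ and $b_j-s$ are bounded away from zero, so each sum has sixth central moment $O(|\bfv|^3)$. Thus $\bfP\{|B^s_{\bfv^+}-M_\bfv(s)|>\epsilon|\bfv|\}=O(|\bfv|^{-3})$ for each $\epsilon>0$. This is summable over $\Z^2_{>0}$. By the Borel--Cantelli lemma, almost surely, for all rational $s\in\sZ$,
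\begin{equation}\label{E:shape}
B^s_{\bfv^+}=M_\bfv(s)+o(|\bfv|)\qquad\text{as }|\bfv|\to\infty .
\end{equation}

The function $\varphi''$ is positive and decreasing. By the density assumption in \eqref{A:par}, there is $c_0>0$ such that $M_\bfv''\ge c_0|\bfv|$ on $\sZ$ for all large $|\bfv|$. If $\zeta(\bfv)\ge t$, then $M_\bfv'(t)\le0$, so $M_\bfv(s)-M_\bfv(t)\ge\frac12c_0|\bfv|(t-s)^2$. If $\zeta(\bfv)\le s$, then $M_\bfv'(s)\ge0$, and the same lower bound holds for $M_\bfv(t)-M_\bfv(s)$. Combine these bounds with \eqref{E:shape}.
\end{proof}

\subsection{Identification of the Busemann limits}
\begin{proof}[Proof of Theorem \ref{T:main}(c)]
Work on the event where part (b), \eqref{E:recover}, \eqref{E:mono} and the conclusion of Lemma \ref{L:LLN} hold. All passage times are computed in $\omega$.

Let $\bfu\le\bfv=(k,\ell)$, and let $s\in\sZ$ be rational. Iterate \eqref{E:recover} until the path leaves $[k]\times[\ell]$, which it does through the north or the east side. This gives
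\begin{equation}\label{E:NE}
B^s_{\bfv^+}-B^s_\bfu=\Max\{N^s_{\bfu,\bfv},E^s_{\bfu,\bfv}\},
\end{equation}
where
\[
N^s_{\bfu,\bfv}=\Max_{i\in[k]}\Bigl\{\Lp_{\bfu,(i,\ell)}+\sum_{i'=i}^k\sI^s_{(i',\ell+1)}\Bigr\},\qquad
E^s_{\bfu,\bfv}=\Max_{j\in[\ell]}\Bigl\{\Lp_{\bfu,(k,j)}+\sum_{j'=j}^\ell\sJ^s_{(k+1,j')}\Bigr\}.
\]
By \eqref{E:mono}, $N^s$ is nonincreasing and $E^s$ is nondecreasing in $s$.

Suppose $\bfu^+\le\bfv$. Lemma \ref{L:comp} gives, for every $i\in[k]$,
\[
\Lp_{\bfu+\bfe_1,(i,\ell)}+\I_{\bfu,\bfv}\le\Lp_{\bfu,(i,\ell)}\le\Lp_{\bfu+\bfe_2,(i,\ell)}+\J_{\bfu,\bfv},
\]
where all three terms are $-\infty$ if $(i,\ell)\not\ge\bfu$. With $(k,j)$ in place of $(i,\ell)$, both inequalities are reversed. Adding the boundary sums and taking $\Max$, we obtain
\begin{equation}\label{E:sandwich}
\begin{aligned}
E^s_{\bfu,\bfv}-E^s_{\bfu+\bfe_1,\bfv}&\le\I_{\bfu,\bfv}\le N^s_{\bfu,\bfv}-N^s_{\bfu+\bfe_1,\bfv},\\
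N^s_{\bfu,\bfv}-N^s_{\bfu+\bfe_2,\bfv}&\le\J_{\bfu,\bfv}\le E^s_{\bfu,\bfv}-E^s_{\bfu+\bfe_2,\bfv}.
\end{aligned}
\end{equation}

Let $z$ and $\bfv_n$ be as in the theorem. Take rationals $s<t<z$ in $\sZ$. For each fixed $\bfu$ we have $E^s_{\bfu,\bfv_n}\le E^t_{\bfu,\bfv_n}\le B^t_{\bfv_n^+}-B^t_\bfu$. By Lemma \ref{L:LLN}, $E^s_{\bfu,\bfv_n}-B^s_{\bfv_n^+}\to-\infty$. Then \eqref{E:NE} forces
\[
N^s_{\bfu,\bfv_n}-B^s_{\bfv_n^+}\to-B^s_\bfu .
\]
Apply this at $\bfu$, $\bfu+\bfe_1$ and $\bfu+\bfe_2$. By \eqref{E:sandwich},
\[
\limsup_n\I_{\bfu,\bfv_n}\le\sI^s_\bfu,\qquad\liminf_n\J_{\bfu,\bfv_n}\ge\sJ^s_\bfu .
\]
Letting $s\uparrow z$ proves two of the four bounds.

Next take rationals $z<s<t$ in $\sZ$. Now $N^t_{\bfu,\bfv_n}\le N^s_{\bfu,\bfv_n}\le B^s_{\bfv_n^+}-B^s_\bfu$, so $N^t_{\bfu,\bfv_n}-B^t_{\bfv_n^+}\to-\infty$ and $E^t_{\bfu,\bfv_n}-B^t_{\bfv_n^+}\to-B^t_\bfu$. By \eqref{E:sandwich} with parameter $t$,
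\[
\liminf_n\I_{\bfu,\bfv_n}\ge\sI^t_\bfu,\qquad\limsup_n\J_{\bfu,\bfv_n}\le\sJ^t_\bfu .
\]
Letting $t\downarrow z$ proves the other two.
\end{proof}

\section{Proof of Theorem \ref{T:Gibbs}}\label{S:pfGibbs}

We are in the i.i.d.\ case at positive temperature. Fix a realization for which Theorem \ref{T:main}(b),(c) and \eqref{E:recover} hold and $0,\theta\notin\Xi$. The rest of the argument is deterministic.

\subsection{Reduction to the bottom row}
By \eqref{E:recover} and passage to one-sided limits, $h^{z\pm}\in\sH$ for all $z$. For a function $h$ on the quadrant, write $h[k]=h(k+1,1)$. Equation \eqref{E:harm} determines each row from the one below it, so an element of $\sH$ is determined by the numbers $h[k]$, $k\ge1$.

Let $\mu$ be the finite measure on $[0,\theta]$ that has an atom of mass $e^{-c}$ at $t$ for each $(t,c)\in\Pi_1$ with $0<t<\theta$. Let $g_k(t)=\exp(-T_{1,k}(t))$. Then $g_1=1$, and each $g_k$ is bounded, nondecreasing and left-continuous on $[0,\theta]$. Since locations are dense, $\mu$ has full support and $g_2$ is strictly increasing. In Corollary \ref{C:line}(a), sum first over the levels $2,\dots,k$. This gives
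\begin{equation}\label{E:moments}
h^{z-}[k]=\int_{[0,z)}g_k\,\dd\mu,\qquad h^{z+}[k]=\int_{[0,z]}g_k\,\dd\mu .
\end{equation}
These formulas also hold at the endpoints. Indeed, $h^{0\pm}[k]=0$, and telescoping gives $h^{\theta\pm}[k]=\exp(-\sum_{i\le k}\omega_{(i,1)})=\exp(-H(0^k\theta))=\exp(-T_{0,k}(\theta))$. For $s\notin\Xi$, we write $h^s$ for the common value of $h^{s\pm}$.

By \eqref{E:rec}, $K_\bfv$ satisfies the equation in \eqref{E:harm} at every $\bfu\ne\bfv$. All the $K_\bfv$ and all elements of $\sH$ satisfy $h(\bfo)=1$ and $0\le h(\bfu+\bfe_i)\le e^{-\omega_\bfu}h(\bfu)$ for every $\bfu$ and $i\in\{1,2\}$. They therefore lie in one compact metrizable set for the topology of pointwise convergence. Let $\sM$ be the closed set of limit points of $K_\bfv$ as $|\bfv|\to\infty$. Then $\sM\subset\sH$, and $\sH$ is compact.

We also need total positivity. Let $i_1<\dots<i_d$, and let $\bfv^1,\dots,\bfv^d$ be distinct vertices on one antidiagonal $\{|\bfv|=N\}$ with $N>i_d+1$, listed from left to right. Then
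\begin{equation}\label{E:LGV}
\det[K_{\bfv^q}(i_p,1)]_{p,q\in[d]}\ge0 .
\end{equation}
Indeed, by the Lindstr\"om--Gessel--Viennot lemma \cite{GV}, $\det[\exp\Lp_{(i_p,1),\bfv^q}]$ is the sum of the weights of the vertex-disjoint path systems from the sources to the targets, each taken with the sign of its permutation. Disjoint up-right paths keep their left-to-right order on antidiagonals, so only the identity permutation occurs.

\subsection{Limit points}
\begin{proof}[Proof of Theorem \ref{T:Gibbs}(a)]
Passing to a subsequence, assume $K_{\bfv_n}\to K$. For each $s\in(0,\theta)\setminus\Xi$, choose $\bfv_n^s$ on the antidiagonal of $\bfv_n$ with $\zeta(\bfv^s_n)\to s$. Both coordinates of $\bfv^s_n$ tend to infinity, so $K_{\bfv^s_n}\to h^s$ by Theorem \ref{T:main}(c). The function $\zeta$ increases strictly from left to right along an antidiagonal. Hence, for large $n$, any finitely many of the vertices $\bfv^s_n$ with $s\ne z$, together with $\bfv_n$, are ordered as their limiting parameters are.

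Apply \eqref{E:LGV} with $d=2$ and $(i_1,i_2)=(1,k+1)$, and let $n\to\infty$. We get $h^s[k]\le K[k]$ for $s<z$ and $K[k]\le h^s[k]$ for $s>z$. Letting $s\to z$ gives
\begin{equation}\label{E:between}
h^{z-}[k]\le K[k]\le h^{z+}[k]\qquad\text{for all }k\ge1 .
\end{equation}
Here the lower bound for $z=0$ and the upper bound for $z=\theta$ hold for every element of $\sH$. If $z\notin\Xi$, then \eqref{E:between} gives $K=h^z$ and we are done.

Suppose $z\in\Xi$, and let $\alpha=\mu(\{z\})>0$. Fix $k\ge2$ and put
\[
X=K[1]-h^{z-}[1],\qquad Y=K[k]-h^{z-}[k].
\]
By \eqref{E:between} and \eqref{E:moments}, $0\le X\le\alpha$. We will show that $Y=g_k(z)X$.

Apply \eqref{E:LGV} with $d=3$ and $(i_1,i_2,i_3)=(1,2,k+1)$. If $h_1,h_2,h_3$ are the limits of the kernels along three sequences ordered from left to right on common antidiagonals, it gives
\begin{equation}\label{E:convex}
(h_2[1]-h_1[1])\,(h_3[k]-h_2[k])\ge(h_3[1]-h_2[1])\,(h_2[k]-h_1[k]).
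\end{equation}
Below, $s$ and $t$ always lie in $(0,\theta)\setminus\Xi$.

First take $(h_1,h_2,h_3)=(h^s,K,h^t)$ with $s<z<t$, and let $s\uparrow z$ and $t\downarrow z$. By \eqref{E:moments}, we get $X(\alpha g_k(z)-Y)\ge(\alpha-X)Y$. This simplifies to $Y\le g_k(z)X$.

Next take $(h_1,h_2,h_3)=(h^s,h^t,K)$ with $s<t<z$. We have $K[1]\ge h^t[1]>h^s[1]$. Since $g_k$ is nondecreasing, \eqref{E:moments} gives $h^t[k]-h^s[k]\ge g_k(s)(h^t[1]-h^s[1])$. So \eqref{E:convex} implies
\[
K[k]-h^t[k]\ge g_k(s)\,(K[1]-h^t[1]).
\]
Let $t\uparrow z$ and then $s\uparrow z$. By left-continuity of $g_k$, we get $Y\ge g_k(z)X$.

Thus $K[k]=(1-\lambda)h^{z-}[k]+\lambda h^{z+}[k]$ for all $k\ge1$, where $\lambda=X/\alpha\in[0,1]$ does not depend on $k$. Since the bottom row determines an element of $\sH$, we conclude that $K=(1-\lambda)h^{z-}+\lambda h^{z+}$.
\end{proof}

\subsection{Extreme points}
\begin{proof}[Proof of Theorem \ref{T:Gibbs}(b)]
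Let $\Sigma_z$ be the segment with endpoints $h^{z-}$ and $h^{z+}$, which may be a single point. By part (a) and compactness of $[0,\theta]$, we have $\sM\subset\bigcup_z\Sigma_z$.

Let $h\in\sH$. Iterating \eqref{E:harm} up to the antidiagonal $\{|\bfv|=N\}$ gives
\[
h(\bfu)=\sum_{|\bfv|=N}p_N(\bfv)K_\bfv(\bfu)\quad\text{for }|\bfu|\le N,\qquad\text{where }p_N(\bfv)=e^{\Lp_{\bfo,\bfv}-\omega_\bfv}h(\bfv).
\]
Taking $\bfu=\bfo$ shows that $p_N$ is a probability vector. By compactness, the laws of $K_\bfv$ under $p_N$ have a subsequential weak limit $Q$ as $N\to\infty$. This limit is supported on $\sM$, and
\begin{equation}\label{E:bary}
h=\int_{\sM}K\,Q(\dd K).
\end{equation}
An extreme point of a compact convex set is the barycenter of no probability measure on that set other than its own point mass \cite[Proposition 1.4]{Phe}. So an extreme $h$ belongs to $\sM$, hence to some $\Sigma_z\subset\sH$, and it must be an endpoint of $\Sigma_z$.

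Conversely, fix $z\in[0,\theta]$ and consider the continuous affine functional
\[
A_z(h)=h[2]-h^{z-}[2]-g_2(z)\bigl(h[1]-h^{z-}[1]\bigr).
\]
By \eqref{E:moments}, $A_z(h^{s\pm})$ is the integral of $|g_2-g_2(z)|$ with respect to $\mu$ over an interval with endpoints $s$ and $z$. It vanishes if $s=z$. It is positive if $s\ne z$, because $g_2$ is strictly increasing and $\mu$ has full support. Thus $A_z\ge0$ on $\sM$, with equality only on $\Sigma_z$. By \eqref{E:bary}, $A_z\ge0$ on $\sH$, and its zero set in $\sH$ is exactly $\Sigma_z$. Therefore $\Sigma_z$ is a face of $\sH$, and its endpoints $h^{z\pm}$ are extreme in $\sH$.
\end{proof}

\end{document}
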